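\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title[Griffiths groups of hypersurfaces]{Rigid rational curves and the Griffiths group of a very general hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rigid rational normal curves are shown to be linearly independent modulo algebraic equivalence on very general hypersurfaces of general type. This gives nonzero Griffiths groups, invisible to the Abel--Jacobi map, in every dimension $n\geq4$ and every degree $d>n+2$ such that $d-n-2$ divides $n-3$. The method is also applied to hypersurfaces of bidegree $(n-1,n+1)$ in $\PP^1\times\PP^n$, where the Griffiths group has infinite rank.
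\end{abstract}

\maketitle

\noindent{\it Success in Circuit lies} -- E. Dickinson

\tableofcontents

\section{Introduction}

This paper addresses the question of whether homological and algebraic equivalence agree for one-cycles on a very general hypersurface of dimension at least four. Let $X\subset\PP^{n+1}_\C$ be such a hypersurface, of degree $d=n+2+b$, so that $K_X=\cO_X(b)$. Write $A_1(X)$ for the space of one-cycles with rational coefficients modulo algebraic equivalence, and
\[
\Griff_1(X):=\ker\{A_1(X)\to H_2(X,\Q)\}
\]
for the Griffiths group. Since $H_3(X,\Q)=0$, there is no Abel--Jacobi invariant with which to detect its elements.

Rational curves of degree $e$ on $X$ are expected to move in a family of dimension $n-3-eb$. Our main result (Theorem \ref{main}) says that, for $b\geq1$, rational normal curves contribute to the Griffiths group \emph{exactly when they are isolated}. If $eb<n-3$, each of them is algebraically equivalent to a rational multiple of a plane section. If $eb=n-3$, there are finitely many, at least two, and they are linearly independent in $A_1(X)$. So $\Griff_1(X)\neq0$ whenever $b$ is a positive divisor of $n-3$. In particular this holds in every dimension for $d=n+3$, the least degree in which $X$ is of general type.

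The proof pairs a rigid curve with a Koszul cohomology class of the ambient space. In \S\ref{first} we compute this pairing by letting $X$ acquire $n-1$ singular points on the curve; in the limit it becomes the value of a polynomial at those points. Only the classes in a certain socle respect algebraic equivalence, and the main difficulty is to find one that sees the curve. In \S\ref{socle} we obtain socle classes from \emph{circuits}: sets of $n-1$ points which fail to impose independent conditions on $|K_X|$, while every proper subset does impose them. These two ingredients are combined with a monodromy argument in \S\ref{rnc}. In \S\ref{product} we use them again to show that a very general hypersurface of bidegree $(n-1,n+1)$ in $\PP^1\times\PP^n$ has a Griffiths group of \emph{infinite} rank for every $n\geq4$ (Theorem \ref{infinite}).

The question starts with Griffiths \cite{Gr}, who showed that the difference of two lines on a very general quintic threefold is not algebraically trivial. Clemens \cite{Cl} proved that the Griffiths group of this threefold has infinite rank, and Albano and Collino \cite{AC} did the same for three-cycles on the cubic sevenfold. All three arguments use the Abel--Jacobi map. By a theorem of Green and Voisin \cite{G2}, that map cannot detect a nontorsion Griffiths class on any other very general hypersurface in projective space. Nori \cite{No} found cycles in its kernel which are not algebraically trivial, and infinite-rank examples of dimensions five and six are deduced from his theorem in \cite{AC}. These cycles are restricted from an ambient variety, however, and projective space has none to offer.

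Effective versions of Nori's theorem, and examples showing its failure in low degree, are due to Paranjape, Nagel and Voisin \cite{Pa,Na,V1}. The extreme case $d=2n-1$ of our theorem, where the curves are lines, lies close to that work. There Green's vanishing theorem \cite{G1} makes every Koszul class a socle class, Nori's argument applies, and we claim no novelty for the nonvanishing. When $e\geq2$ this vanishing is no longer available, and one needs the finer invariant which Voisin \cite{V2} introduced to study Jacobians; Proposition \ref{criterion} below is a dual form of her criterion. To our knowledge, the cases $e\geq2$ of Theorem \ref{main} give the first very general hypersurfaces of general type and degree less than $2n-1$ with nonzero Griffiths group.

We end with some conventions. Throughout, $n\geq4$ and $p:=n-2$, and cycle groups have $\Q$-coefficients. The ambient variety $Y$ is $\PP^{n+1}$ or $\PP^1\times\PP^n$, with a very ample line bundle $L$. We put
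\[
W:=H^0(Y,L),\qquad \omega:=K_Y\otimes L,\qquad M:=\ker(W\otimes\cO_Y\to L).
\]
The universal hypersurface $\cX\subset W\times Y$ is the total space of $M$, and $X_F$ is its fiber over $F\in W$. We call $X_F$ \emph{very general} if the coefficients of $F$ are algebraically independent over $\Q$. Let $k=\C(W)$. For such an $F$ there is a field isomorphism $\bar k\cong\C$ sending the coordinate functions to the coefficients of $F$. It identifies $X_F$ with the geometric generic fiber $X_{\bar k}$ as a scheme, and preserves algebraic equivalence. It therefore suffices to prove our theorems for $X_{\bar k}$.

\section{A first look at the invariant: rigid rational curves}\label{first}

This section is a computation on $\PP^1$. Its meaning for cycles is explained in \S\ref{socle}.

\subsection{Rigid pairs}
Let $C\subset Y$ be a smooth rational curve with $\deg\omega|_C=n-3$. On $C$, the symbol $\cO(j)$ always denotes the line bundle of degree $j$. Having chosen an affine coordinate $t$, we view its sections as polynomials of degree $\leq j$. Write $L|_C=\cO(\ell)$ and $N:=N_{C/Y}$. The bundle $N$ has rank $n$ and degree $\ell-n+1$, and it is globally generated because $Y$ is homogeneous.

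If $F\in W$ vanishes on $C$, its normal derivative is a homomorphism
\[
u=dF:N\to\cO(\ell).
\]
We call $(F,C)$ a \emph{rigid pair} if $H^0(u)$ is bijective. In that case $u$ is surjective, so $X=X_F$ is smooth along $C$, though it may be singular elsewhere. Moreover $N_{C/X}=\ker u$ has no cohomology, so $N_{C/X}\cong\cO(-1)^{n-1}$. The rigid pairs thus form an open subscheme $R$ of the relative Hilbert scheme of $\cX/W$, and $R$ is \'etale over $W$.

\subsection{The functional}
Given a rigid pair and $G\in W$, set $v(G):=H^0(u)^{-1}(G|_C)\in H^0(N)$. When $F$ is deformed to $F+\epsilon G$, the curve moves with velocity $-v(G)$. If $G$ vanishes at $x\in C$, then $v(G)(x)\in\ker u$. So $v$ induces a homomorphism
\[
\mu:M|_C\to N_{C/X}.
\]
The map $u$ also identifies $\det N_{C/X}\otimes L$ with $\det N$, hence $\det N_{C/X}\otimes\omega$ with $K_C$. For
\[
\varphi\in H^1(Y,\textstyle\bigwedge^{n-1}M\otimes\omega),
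\]
we let $\lambda_\varphi(F,C)\in H^1(C,K_C)=\C$ be the image of $\varphi$ under $\bigwedge^{n-1}\mu$.

The construction works in families, so $\lambda_\varphi$ is a regular function on $R$. Replacing $F$ by $cF$ divides both $\mu$ and the identification of determinants by $c$. Therefore
\begin{equation}\label{homog}
\lambda_\varphi(cF,C)=c^{-n}\lambda_\varphi(F,C).
\end{equation}

\subsection{Classes given by polynomials}\label{poly}
Regard an element of $H^0(L\otimes\omega)\otimes W^{\otimes p}$ as a multihomogeneous polynomial $f(x_0;x_1,\dots,x_p)$ in $p+1$ points of $Y$. Suppose that
\begin{equation}\label{C1}
f=0\quad\text{whenever }x_0=x_j\text{ for some }1\leq j\leq p.
\end{equation}
The antisymmetrization $\Phi$ of $f$ in $x_1,\dots,x_p$ is then a section of $\bigwedge^pM\otimes L\otimes\omega$. We denote by $\varphi_f$ its image under the connecting map of
\begin{equation}\label{koszul}
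\textstyle 0\to\bigwedge^{p+1}M\otimes\omega\to\bigwedge^{p+1}W\otimes\omega\to\bigwedge^pM\otimes L\otimes\omega\to0 .
\end{equation}
In this notation a section of the middle term is a polynomial $\Psi(w;x_0,\dots,x_p)$, alternating in the $x_i$, and the surjection in \eqref{koszul} sets $w=x_0$.

Let $V:=H^0(\cO(\ell-1))$. By \eqref{C1}, the restriction of $f$ to $C^{p+1}$ factors as
\[
f=\rho(t_0,\dots,t_p)\prod_{j=1}^p(t_j-t_0).
\]
Since $\omega|_C=\cO(p-1)$, the polynomial $\rho$ has degree $\leq\ell-1$ in each variable. Put
\[
\bar\rho:=\sum_{\sigma\in\mathfrak S_{p+1}}\sgn(\sigma)\,\rho(t_{\sigma(0)},\dots,t_{\sigma(p)})\in\textstyle\bigwedge^{p+1}V .
\]
For a rigid pair, the subspace $V_u:=u(H^0(N(-1)))$ has codimension $n-1=p+1$ in $V$.

\begin{lemma}\label{formula}
We have $\lambda_{\varphi_f}(F,C)\neq0$ if and only if $\bar\rho$ has nonzero image in the line $\bigwedge^{p+1}(V/V_u)$.
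\end{lemma}

\begin{proof}
Let $M_C$ be the kernel of $H^0(\cO(\ell))\otimes\cO\to\cO(\ell)$. Its fiber at $t$ consists of the polynomials $(s-t)g(s)$ with $g\in V$, so $M_C=V\otimes\cO(-1)$. Restriction to $C$ gives a map $M|_C\to M_C$ through which $\mu$ factors. It carries \eqref{koszul} to the analogous sequence for $M_C$. It carries $\Phi$ to the section of
\[
\textstyle\bigwedge^pM_C\otimes\cO(\ell+p-1)=\bigwedge^pV\otimes\cO(\ell-1)
\]
obtained by antisymmetrizing $\rho$ in $t_1,\dots,t_p$.

Now consider
\begin{equation}\label{euler}
0\to M_C(-1)\to H^0(\cO(\ell))\otimes\cO(-1)\to\cO(\ell-1)\to0 .
\end{equation}
Its connecting map $V\to V\otimes H^1(\cO(-2))$ is an $\mathrm{SL}_2$-equivariant isomorphism, hence a nonzero scalar. Exterior multiplication maps $\bigwedge^pV\otimes\eqref{euler}$ to the analogue of \eqref{koszul} for $M_C$, and is the identity (up to sign) on the right-hand terms. So the image of $\varphi_f$ in
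\[
\textstyle H^1(\bigwedge^{p+1}M_C\otimes\omega)=\bigwedge^{p+1}V\otimes H^1(\cO(-2))
\]
is a nonzero multiple of $\bar\rho$.

Finally, $H^0(u)^{-1}$ maps \eqref{euler} to
\[
0\to N_{C/X}(-1)\to N(-1)\to\cO(\ell-1)\to0,
\]
again by the identity on the right. As $H^1(N(-1))=0$, the connecting map here identifies $V/V_u$ with $H^1(N_{C/X}(-1))$. Thus, for a suitable trivialization of $N_{C/X}(1)$, the map $M_C\to N_{C/X}$ is the projection $V\otimes\cO(-1)\to(V/V_u)\otimes\cO(-1)$. The lemma follows.
\end{proof}

\subsection{The singular limit}
Write $N=\bigoplus_{i=1}^n\cO(a_i)$, with $a_i\geq0$ and $a:=\sum a_i=\ell-n+1$. The homomorphism $N\to\cO(\ell)$ whose $i$th component is
\[
t^{(a_1+1)+\dots+(a_{i-1}+1)}
\]
is bijective on global sections. Hence so is a general $u\in\mathrm{Hom}(N,\cO(\ell))$.

Suppose that $\bar\rho\neq0$, and choose $\tau_0,\dots,\tau_p\in\C$ (necessarily distinct) with $\bar\rho(\tau_0,\dots,\tau_p)\neq0$. Let $u_0$ be the homomorphism whose $i$th component is
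\[
t^{a_1+\dots+a_{i-1}}\prod_{j=0}^p(t-\tau_j).
\]
A hypersurface with $dF=u_0$ is singular at the points $\tau_j$ of $C$. The map $u_0$ sends $H^0(N(-1))$ isomorphically onto the space of all elements of $V$ vanishing at these points. So if $\varepsilon_1,\dots,\varepsilon_a$ is a basis of $H^0(N(-1))$, the polynomial function
\[
u\longmapsto u(\varepsilon_1)\wedge\dots\wedge u(\varepsilon_a)\wedge\bar\rho\ \in\textstyle\bigwedge^\ell V
\]
takes at $u_0$ a nonzero multiple of the value $\bar\rho(\tau_0,\dots,\tau_p)$. It is therefore nonzero for general $u$. With Lemma \ref{formula}, this proves:

\begin{prop}\label{limit}
Assume that every homomorphism $N\to\cO(\ell)$ is the normal derivative of some $F\in W$ vanishing on $C$, and that $\bar\rho\neq0$. Then for a general such $F$ the pair $(F,C)$ is rigid, and $\lambda_{\varphi_f}(F,C)\neq0$.
\end{prop}

\subsection{An example: conics on the octic fivefold}\label{toy}
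Take $Y=\PP^6$ and $L=\cO(8)$, so that $\omega=\cO(1)$ and $p=3$. Let $C$ be the conic $(1:t:t^2:0:\dots:0)$, and let $[ijk]$ be the determinant of the first three coordinates of $x_i,x_j,x_k$. Define $f$ as the product of $[012][013][023]$ with the sixth power of the first coordinate of each of the four points. On $C$ each bracket is a Vandermonde determinant, and
\[
\rho=\prod_{0\leq i<j\leq3}(t_j-t_i).
\]
This is already alternating, so $\bar\rho\neq0$. The other hypothesis of Proposition \ref{limit} will be checked in Lemma \ref{conditions}. Notice that $f$ vanishes as soon as $x_0$ and two of the other points are collinear. In particular $\varphi_f$ restricts to zero on lines, which move in a one-parameter family on the octic.

\section{Cycle-theoretic picture: socle classes and circuits}\label{socle}

We now relate $\lambda_\varphi$ to algebraic equivalence, and give a recipe for the classes $\varphi$ to which the relation applies.

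\subsection{The criterion}
Each $\alpha\in W^\vee$ defines a contraction $\iota_\alpha:\bigwedge^{n-1}M\to\bigwedge^{n-2}M$.

\begin{defn}
A class $\varphi\in H^1(Y,\bigwedge^{n-1}M\otimes\omega)$ is a \emph{socle class} if $\iota_\alpha\varphi=0$ in $H^1(Y,\bigwedge^{n-2}M\otimes\omega)$ for all $\alpha\in W^\vee$.
\end{defn}

The next statement is adapted from \cite[\S1]{V2}. We include a proof, since the form we need is somewhat different. It uses the cycle class $\cl:\CH^q(-)\to H^q(-,\Omega^q)$ on smooth quasi-projective varieties, which commutes with pullbacks, products and proper push-forwards; see \cite{EZ,CR}.

\begin{prop}\label{criterion}
Let $B$ be an irreducible variety \'etale over $W$. Let $\cC_1,\dots,\cC_r\subset\cX_B$ be the families of curves given by $r$ morphisms $B\to R$ over $W$. Suppose that on the geometric generic fiber, $\sum c_i\cC_i$ (with $c_i\in\Q$) is algebraically equivalent to the restriction of a cycle on $Y$. Then for every socle class $\varphi$,
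\[
\sum_i c_i\lambda_\varphi(F,C_i)=0\quad\text{identically on }B.
\]
\end{prop}

\begin{proof}
By continuity we may replace $B$ by any irreducible variety \'etale over it. So we may assume that $B$ is affine and $\cX_B\to B$ is smooth. Fix a closed fiber $X=X_F$.

The relative tangent bundle of $\cX_B\to Y$ is the pullback of $M$, which gives a map $\Omega^{n-1}_{\cX_B}\to\bigwedge^{n-1}M^\vee|_X$. Applying it, and pairing with $\varphi|_X\in H^1(X,\bigwedge^{n-1}M\otimes K_X)$ by Serre duality, we obtain a linear form $\langle\,\cdot\,,\varphi\rangle$ on $H^{n-1}(\cX_B,\Omega^{n-1})$. This form kills classes pulled back from $Y$. It also kills $d\alpha\wedge\beta$ for $\alpha\in W^\vee$ and $\beta\in H^{n-1}(\cX_B,\Omega^{n-2})$, because exterior product with $d\alpha$ is adjoint to $\iota_\alpha$.

The smooth subvariety $\cC_i$ meets $X$ transversally along $C_i$. The restriction of $\cl(\cC_i)$ to $X$ is therefore Serre dual to the functional
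\[
\textstyle H^1(X,\bigwedge^{n-1}T_{\cX_B}|_X\otimes K_X)\to H^1(C_i,\det N_{C_i/X}\otimes K_X)=\C
\]
induced by the projection $T_{\cX_B}|_{C_i}\to N_{\cC_i/\cX_B}|_{C_i}=N_{C_i/X}$. Since the curve moves with velocity $-v(G)$ in the direction $G$, this projection restricts to $\mu$ on $M$. Hence, up to a universal sign,
\[
\langle\cl(\cC_i),\varphi\rangle=\lambda_\varphi(F,C_i).
\]

Let $z$ be the difference between $\sum c_i\cC_i$ and the cycle from $Y$. Spreading out the algebraic equivalence, we may assume that $B$ was chosen so that
\[
z=\pi_*\big(\Gamma\cdot(P_1-P_0)\big)\quad\text{in }\CH^{n-1}(\cX_B).
\]
Here $\cD\to B$ is a smooth projective family of connected curves with sections $P_0$ and $P_1$, the cycle $\Gamma$ lies in $\CH^{n-1}(\cX_B\times_B\cD)$, and $\pi$ is the projection to $\cX_B$. As $B$ is affine and $\Omega^1_B=W^\vee\otimes\cO_B$, there is an exact sequence
\[
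W^\vee\otimes H^1(\cD,\cO)\to H^1(\cD,\Omega^1_\cD)\to H^1(\cD,\Omega^1_{\cD/B})=H^0(B,\cO_B).
\]
The second map sends the class of a divisor to its relative degree. So $\cl(P_1-P_0)=\sum_j d\alpha_j\wedge\beta_j$ with $\alpha_j\in W^\vee$ and $\beta_j\in H^1(\cD,\cO)$. The projection formula now gives
\[
\cl(z)=\sum_j\pm\,d\alpha_j\wedge\pi_*\big(\cl(\Gamma)\cdot\beta_j\big),
\]
whence $\langle\cl(z),\varphi\rangle=0$.
\end{proof}

\subsection{A source of socle classes}
Koszul cohomology can be described through the conditions that finite sets impose on a linear system. This point of view is due to Green and Voisin \cite{G1,V3}; see also \cite{EL}. It suggests the following test, which asks that the values $(f,0,\dots,0)$ at $x_0,\dots,x_p$ be interpolated by a section of $\omega$ once any one of $x_1,\dots,x_p$ is forgotten.

\begin{lemma}\label{circuit}
Let $f$ satisfy \eqref{C1}. Suppose that for each $1\leq j\leq p$ there is a polynomial $g_j(w;x_0,\dots,x_p)\in H^0(\omega)\otimes W^{\otimes(p+1)}$ such that
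\[
g_j|_{w=x_0}=f,\qquad g_j|_{w=x_i}=0\quad\text{for }i\notin\{0,j\}.
\]
Then $\varphi_f$ is a socle class.
\end{lemma}

\begin{proof}
The space $W^\vee$ is spanned by evaluations at points $y\in Y$. Contraction commutes, up to sign, with the connecting maps of \eqref{koszul} and of its analogue with $p-1$ in place of $p$. So we must show that $\Phi(x_0;x_1,\dots,x_{p-1},y)$ comes from $H^0(\omega)\otimes\bigwedge^pW$.

This polynomial is a signed sum of $p$ terms. The $j$th is obtained by putting $y$ in the $j$th place of $f$ and antisymmetrizing in the other points except $x_0$. Put $y$ in the $j$th place of $g_j$, and antisymmetrize in all of the other $p$ points, \emph{including} $x_0$. The result is an element $\Psi_j\in H^0(\omega)\otimes\bigwedge^pW$. Setting $w=x_0$ in $\Psi_j$ kills every summand in which $x_0$ has left the zeroth place. What remains is the $j$th term.
\end{proof}

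For instance, the class in \S\ref{toy} passes this test: one obtains $g_3$ from $f$ by replacing the factor $[012]$ with $[w12]$, and similarly for $g_1$ and $g_2$.

\section{Rational normal curves on a very general hypersurface}\label{rnc}

In this section $Y=\PP^{n+1}$ and $L=\cO(d)$, with $d=n+2+b$ and $b\geq1$. Thus $\omega=\cO(b)$.

\subsection{The incidence variety and its monodromy}
Fix $1\leq e\leq n+1$. Let $\cH$ be the variety of rational normal curves of degree $e$ in $Y$, each spanning some $\PP^e$. It is irreducible of dimension $(n+2)(e+1)-4$. The incidence variety $I\subset W\times\cH$ is a vector subbundle of corank $ed+1$. So $I$ is irreducible, and
\[
m:=\dim I-\dim W=n-3-eb.
\]

\begin{lemma}\label{conditions}
Let $C\neq C'$ be curves in $\cH$, and let $\kappa$ be the length of $C\cap C'$.
\begin{enumerate}
\item[(a)] Every homomorphism $N_{C/Y}\to\cO(ed)$ is the normal derivative of some $F\in W$ vanishing on $C$.
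\item[(b)] We have $\kappa\leq2e$, and $C\cup C'$ imposes exactly $2(ed+1)-\kappa$ conditions on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a vector bundle $\mathcal E$ on $\PP^1$ is generated by a space $U$ of sections. The kernel of $U\otimes\cO\to\mathcal E$ is a sum of line bundles of degrees between $-\deg\mathcal E$ and $0$. Hence $U\otimes H^0(\cO(j))\to H^0(\mathcal E(j))$ is onto for $j\geq\deg\mathcal E-1$.

Rational normal curves are projectively normal, and are cut out scheme-theoretically by quadrics. The quadrics through $C$ generate $N_{C/Y}^\vee(2e)$, which has degree $e(n-2)+2$. Taking $j=e(d-2)$ gives (a). The quadrics through $C'$ generate the line bundle $\cO(2e)(-C\cap C')$ on $C$, so $2e-\kappa\geq0$. The same choice of $j$ shows that the forms in $W$ vanishing on $C'$ restrict onto $H^0(\cO(ed)(-C\cap C'))$. This gives (b).
\end{proof}

Let $H$ be the geometric generic fiber of $I\to W$. It parametrizes the curves of $\cH$ lying on $X_{\bar k}$, and is either empty or of pure dimension $m$. We study it by counting pairs, in the manner of Harris \cite{Ha}.

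\begin{lemma}\label{monodromy}
Suppose that $H$ is nonempty. If $m>0$, then $H$ is irreducible. If $m=0$, then $\mathrm{Gal}(\bar k/k)$ acts transitively on $H$, and on the set of ordered pairs of distinct points of $H$.
\end{lemma}

\begin{proof}
Fix $C'\in\cH$ and $1\leq\kappa\leq2e$. We claim that the curves $C\neq C'$ meeting $C'$ in length $\kappa$ have codimension $>\kappa$ in $\cH$.

Parametrize $C$ by an $(n+2)$-tuple of binary forms of degree $e$, and set $\kappa'=\min(\kappa,e+1)$. Some effective divisor $D$ of degree $\kappa'$ on $\PP^1$ is mapped into $C'$. For fixed $D$, restriction of tuples to $D$ is a linear surjection onto a space of dimension $(n+2)\kappa'$. In that space, the maps from $D$ to the punctured cone over $C'$ (a smooth surface) form a subvariety of dimension $2\kappa'$. Letting $D$ vary, we find codimension at least $(n-1)\kappa'$. Since $n\geq4$ and $\kappa\leq2\kappa'$, the claim follows.

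By Lemma \ref{conditions}(b), the locus in $I\times_WI$ where the two curves are disjoint is a vector bundle over an open subset of $\cH\times\cH$. It is irreducible of dimension $\dim W+2m$. By the same lemma and the claim, the locus where they are distinct but meet has smaller dimension. The diagonal is irreducible of dimension $\dim W+m$.

Now the Galois orbits of irreducible components of $H\times H$ correspond to the components of $I\times_WI$ dominating $W$, and each of the latter has dimension $\dim W+2m$. If $m>0$ there is only one orbit, which forces $H$ to be irreducible. If $m=0$, the diagonal is one orbit and there is at most one other.
\end{proof}

\subsection{A socle class that sees the curve}
Assume now that $eb=n-3$, so that $p=eb+1$. Choose $C\in\cH$ spanning the $\PP^e$ defined by the vanishing of all but the first $e+1$ coordinates. For an $e$-element subset $T\subset\{1,\dots,p\}$, let $[w,T]$ be the determinant of the first $e+1$ coordinates of $w$ and of the points $x_i$, $i\in T$.

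Cover $\{1,\dots,p\}$ by the chain of overlapping blocks
\[
J_i:=\{(i-1)e+1,\ \dots,\ ie+1\},\qquad 1\leq i\leq b,
\]
and put
\[
f_0:=\prod_{i=1}^b\ \prod_{j\in J_i}\,[x_0,J_i\setminus\{j\}].
\]
This has degree $(e+1)b$ in $x_0$. Its degree in $x_j$ is $e$ times the number of blocks containing $j$, hence at most $eb$. As $d-eb=b+5$, we obtain an element
\[
f:=f_0\cdot G_0(x_0)\cdots G_p(x_p)\ \in H^0(L\otimes\omega)\otimes W^{\otimes p}
\]
from any forms $G_i$ of the complementary degrees, and all these degrees are at least $b+5$.

Every index $j\geq1$ occurs in some bracket, so \eqref{C1} holds. To apply Lemma \ref{circuit}, take $j\in J_r$ and define
\[
T_i:=\begin{cases}
J_i\setminus\{\max J_i\}&\text{if }i<r,\\
J_r\setminus\{j\}&\text{if }i=r,\\
J_i\setminus\{\min J_i\}&\text{if }i>r.
\end{cases}
\]
These $b$ sets partition $\{1,\dots,p\}\setminus\{j\}$, and $\prod_i[x_0,T_i]$ divides $f_0$. Hence
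\[
g_j:=f\cdot\prod_{i=1}^b\frac{[w,T_i]}{[x_0,T_i]}
\]
is a polynomial of degree $b$ in $w$ and degree $d$ in each of $x_0,\dots,x_p$. It has the required values at $w=x_i$. So $\varphi_f$ is a socle class for every choice of the $G_i$.

It remains to choose them. Fix distinct points $\tau_0,\dots,\tau_p\in\C\subset C$. Since $e(b+5)\geq p$, we can take $G_i$ to vanish at $\tau_j$ for $j\neq i$, but not at $\tau_i$. Then only the identity permutation contributes to $\bar\rho(\tau_0,\dots,\tau_p)$. Its contribution is nonzero, because any $e+1$ distinct points of $C$ are linearly independent. Thus $\bar\rho\neq0$, and Proposition \ref{limit} and Lemma \ref{conditions}(a) give:

\begin{prop}\label{nonzero}
If $eb=n-3$, there are a socle class $\varphi$ and a rigid pair $(F,C)\in I$ with $\lambda_\varphi(F,C)\neq0$.
\end{prop}

\subsection{Independence}
Let $h$ be the hyperplane class. Since $\cX$ is a vector bundle over $Y$ and $\CH^*(\cX)\to\CH^*(X_k)$ is onto, the ring $\CH^*(X_k)$ is generated by $h$. In particular,
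\begin{equation}\label{franchetta}
\text{every Galois-invariant one-cycle on $X_{\bar k}$ has class in }\Q\,h^{n-1}.
\end{equation}

If $m<0$, then $H$ is empty. Suppose that $m>0$, and let $C\in H$. By Lemma \ref{monodromy} the Galois conjugates of $C$ are all algebraically equivalent. Applying \eqref{franchetta} to their sum and comparing degrees, we get $C=\frac edh^{n-1}$ in $A_1(X_{\bar k})$.

Suppose that $m=0$. By Proposition \ref{nonzero}, the rigid pairs form a dense open subset $B\subset I$, which is \'etale over $W$ and on which some $\lambda_\varphi$ with $\varphi$ a socle class is not identically zero. So $H$ is finite and nonempty. By Proposition \ref{criterion}, no $C\in H$ is algebraically equivalent to a multiple of $h^{n-1}$. In view of \eqref{franchetta}, the curves in $H$ cannot all have the same class; in particular there are at least two.

The kernel of $\Q^H\to A_1(X_{\bar k})$ is Galois-stable. For reasons of degree it lies in the subspace of vectors with sum zero, and we have just seen that it is not the whole of that subspace. But this subspace is an irreducible representation, since the action on $H$ is doubly transitive (Lemma \ref{monodromy}). So the kernel is zero. As $H_2(X,\Q)=\Q$, we have proved:

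\begin{thm}\label{main}
Let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d=n+2+b$, where $n\geq4$ and $b\geq1$. Let $1\leq e\leq n+1$.
\begin{enumerate}
\item[(i)] If $eb>n-3$, then $X$ contains no rational normal curve of degree $e$.
\item[(ii)] If $eb<n-3$, then every such curve on $X$ has class $\frac edh^{n-1}$ in $A_1(X)$.
\item[(iii)] If $eb=n-3$, then the number $\nu$ of such curves on $X$ is finite and at least $2$, and their classes are linearly independent in $A_1(X)$.
\end{enumerate}
In particular, if $d-n-2$ divides $n-3$, then $\dim\Griff_1(X)\geq\nu-1>0$.
\end{thm}

\subsection{The remaining degrees}
For Fano hypersurfaces of index at least two, $\Griff_1$ vanishes by \cite{TZ}. It is natural to ask whether $\Griff_1(X)=0$ for very general $X$ when $b\geq1$ does not divide $n-3$. Theorem \ref{main} settles this only for the subspace spanned by rational normal curves.

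Our method says nothing in the Calabi--Yau case $b=0$, because there are then no nonzero socle classes. Indeed, every class $\varphi$ is represented by a polynomial $\Phi$ as in \S\ref{poly}. When $\omega$ is trivial, the socle condition makes $\Phi$ alternating in $x_0,\dots,x_{p-1}$ as well as in $x_1,\dots,x_p$. Since $p\geq2$, it is then alternating in all the points, and $\varphi=0$. We do not know whether the Griffiths group of a very general sextic fourfold vanishes.

\section{Application to infinite generation}\label{product}

Now let $Y=\PP^1\times\PP^n$ and $L=\cO(n-1,n+1)$, so that $\omega=\cO(n-3,0)$. Every section $C$ of $Y\to\PP^1$ has $\deg\omega|_C=n-3$, whatever its degree in $\PP^n$. We take for $t$ the coordinate on $\PP^1$, and write $t_i$, $t_w$ for its values at $x_i$, $w$.

Put $W':=H^0(Y,\cO(n-2,n+1))$. For $G_0,\dots,G_p\in W'$, the (dehomogenized) polynomials
\[
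f=\prod_{j=1}^p(t_j-t_0)\prod_{i=0}^pG_i(x_i),\qquad g_j=f\cdot\prod_{i\notin\{0,j\}}\frac{t_i-t_w}{t_i-t_0}
\]
satisfy the hypotheses of Lemma \ref{circuit}. On a section $C$ we have $\rho=G_0\otimes\dots\otimes G_p$. So by Lemma \ref{formula}, for a rigid pair $(F,C)$ with $C$ a section,
\begin{equation}\label{span}
W'|_C+V_u=V\ \Longrightarrow\ \lambda_\varphi(F,C)\neq0\text{ for some socle class }\varphi .
\end{equation}

\subsection{A family of singular hypersurfaces}
Following the strategy of Clemens \cite{Cl}, we specialize to hypersurfaces containing a fixed surface with infinitely many rational curves. Let $\PP^2\subset\PP^n$ be the plane $z_1=\dots=z_{n-2}=0$, and let $E_0,E_1$ be general cubic forms on it. The equation $E:=E_0+tE_1=0$ defines a rational elliptic surface $S\subset\PP^1\times\PP^2$. It has infinitely many sections $C$, and each has $N_{C/S}=\cO(-1)$. The normal bundle of $S$ in $Y$ is the restriction of
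\[
\cN:=\cO(1,3)\oplus\cO(0,1)^{n-2}.
\]

Let $\cA$ be the vector space of homomorphisms $\cO(-1,0)^{n-2}\to\cN$ on $\PP^1\times\PP^2$. We view $A\in\cA$ as an $(n-1)\times(n-2)$ matrix of forms on $Y$. Appending the column $(E,z_1,\dots,z_{n-2})$ and taking the determinant gives a form $F_A\in W$ which vanishes on $S$. Along a section $C\subset S$, its normal derivative is the composite
\[
u:\ N\longrightarrow\cN|_C\xrightarrow{\ u_A\ }\cO(\ell),\qquad u_A(\xi)=\det(A\,|\,\xi),
\]
where the first map is surjective with kernel $N_{C/S}$.

Let $D_C\subset\cA$ be the set of $A$ which fail to be injective at some point of $C$. For $A\notin D_C$, the map $u_A$ is surjective with kernel $\cO(-1)^{n-2}$. Then $\ker u$ is an extension of $\cO(-1)^{n-2}$ by $\cO(-1)$, so $(F_A,C)$ is a rigid pair.

We shall use the following standard fact. Suppose a bundle of rank $n-1$ on a curve is generated by each of $n-2$ spaces of sections. Then general members of these spaces, one from each, are independent at every point. (Add them one at a time: a general section from a generating space of a bundle of rank $\geq2$ on a curve has no zeros.) Note also that the summands of $\cN(1,0)$ are very ample on $\PP^1\times\PP^2$.

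\begin{lemma}\label{divisors}
Each $D_C$ is a proper irreducible closed subset of $\cA$. If $C\neq C'$, then $D_C\cap D_{C'}$ has codimension at least two.
\end{lemma}

\begin{proof}
Evaluation at any $x\in C$ maps $\cA$ onto the space of $(n-1)\times(n-2)$ matrices, in which the non-injective ones form an irreducible subvariety of codimension two. So the pairs $(x,A)$ with $A$ not injective at $x$ form an irreducible closed subset of $C\times\cA$ of dimension $\dim\cA-1$. Its image is $D_C$.

Next choose $x\in C\setminus C'$. Let the first column of $A$ be general among those vanishing at $x$, and let the other columns be general. By the fact above, $A$ is injective along $C'$. Thus $D_C\not\subset D_{C'}$.
\end{proof}

\subsection{Nonvanishing on every section}

\begin{lemma}\label{everysection}
For each section $C\subset S$ and general $A\in\cA$, we have $W'|_C+V_u=V$.
\end{lemma}

\begin{proof}
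Put $V':=u_A(H^0(\cN|_C(-1)))$. For $A\notin D_C$ the map $u_A$ is injective on $H^0(\cN|_C(-1))$. Moreover $H^0(N(-1))$ has codimension one in this space, since $H^1(N_{C/S}(-1))=\C$. So $V_u$ is a hyperplane in $V'$. It suffices to show that $W'|_C+V'=V$, and that $W'|_C$ contains an element of $V'\setminus V_u$.

The first condition is open in $A$, so we may check it at a degenerate point. Choose distinct points $\tau_1,\dots,\tau_{n-2}\in\C\subset C$, and let the $j$th column of $A$ be general among those vanishing at $\tau_j$. On $C$, divide this column by $t-\tau_j$. By very ampleness and the fact above, the resulting map $\tilde A:\cO^{n-2}\to\cN|_C$ is injective at every point. Therefore
\[
u_A=\prod_j(t-\tau_j)\cdot\det(\tilde A\,|\,\cdot\,),
\]
where the second factor is a surjection $\cN|_C\to\cO(\ell-n+2)$ with trivial kernel. As $H^1(\cO(-1))=0$, it follows that $V'$ is the space of all elements of $V$ vanishing at the $\tau_j$. Forms in $W'$ take arbitrary values at these $n-2$ points, so $W'|_C+V'=V$.

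For the second condition, let $E'$ be a cubic form on $\PP^2$, and put $\xi=(E',0,\dots,0)\in H^0(\cN(-1,0))$. Then $\det(A\,|\,\xi)$ belongs to $W'$ and restricts to an element of $V'$. This element lies in $V_u$ only if $E'|_C$ lifts to a section $\eta$ of $N_{C/\PP^1\times\PP^2}(-1)$. Suppose, for a contradiction, that this happens for every $E'$.

Deform $S$ to the surface
\[
S_\epsilon:\quad E_0+t(E_1+\epsilon E')=0 .
\]
The $(-1)$-curve $C$ deforms to a section $C_\epsilon$. Its velocity is the unique section of $N_{C/\PP^1\times\PP^2}$ mapping to $-tE'$, namely $-t\eta$. This vanishes at $t=0$. So the point $q(\epsilon)$ where $C_\epsilon$ meets the fixed smooth cubic $\{E_0=0\}$ is stationary to first order.

On the other hand, $S_\epsilon$ is the blow-up of $\PP^2$ at nine points $q_i(\epsilon)$ of this cubic, and the class of $C_\epsilon$ in the Picard lattice is constant. Hence there are integers $m_0,\dots,m_9$ with
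\[
q(\epsilon)\sim m_0h-\sum_{i=1}^9m_iq_i(\epsilon)
\]
on the cubic, where $h$ is the class of a line. Measuring velocities with a nonzero holomorphic differential, we get $\sum m_i\dot q_i=0$. As $E'$ varies, $\sum q_i(\epsilon)$ moves in every direction of the complete linear system $|3h|$. So $(\dot q_i)$ runs through all vectors with $\sum\dot q_i=0$, and $m_1=\dots=m_9$. Taking degrees gives $1=3m_0-9m_1$, which is absurd.
\end{proof}

\subsection{Separating the sections by their poles}
Let $C_1,\dots,C_r$ be distinct sections of $S$, and let $\cA^\circ:=\cA\setminus\bigcup_iD_{C_i}$. The morphism
\[
\cA^\circ\to R\times_W\dots\times_WR,\qquad A\mapsto(F_A,C_1,\dots,C_r),
\]
lands in one connected component $B$ of the target. This $B$ is irreducible and \'etale over $W$. Its generic point gives $r$ sections of $X_{\bar k}\to\PP^1$, and we claim that they are independent in $A_1(X_{\bar k})$.

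Suppose there is a relation with coefficients $c_i$, where (say) $c_1\neq0$. By Lemma \ref{everysection} and \eqref{span}, there is a socle class $\varphi$ such that, writing $\lambda_i(A):=\lambda_\varphi(F_A,C_i)$, the function $\lambda_1$ is not identically zero. Proposition \ref{criterion} gives
\[
c_1\lambda_1=-\sum_{i>1}c_i\lambda_i\quad\text{on }\cA^\circ .
\]
The left side is regular away from $D_{C_1}$, and the right side is regular away from $\bigcup_{i>1}D_{C_i}$. By Lemma \ref{divisors}, $\lambda_1$ is regular outside a subset of codimension two, so it is a polynomial on $\cA$. But $F_{cA}=c^{n-2}F_A$, so \eqref{homog} shows that $\lambda_1$ is homogeneous of negative degree $-n(n-2)$. This forces $\lambda_1=0$, a contradiction.

Since $r$ was arbitrary, we arrive at the following analogue of Clemens's theorem. Its last assertion is the Lefschetz hyperplane theorem.

\begin{thm}\label{infinite}
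Let $n\geq4$, and let $X\subset\PP^1\times\PP^n$ be a very general hypersurface of bidegree $(n-1,n+1)$. The sections of $X\to\PP^1$ with normal bundle $\cO(-1)^{n-1}$ span an infinite-dimensional subspace of $A_1(X)$. Hence $\Griff_1(X)$ is infinite-dimensional, although $H_3(X,\Q)=0$.
\end{thm}

\end{document}
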